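\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\proc}[1]{\textnormal{\scshape#1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PT}{P\u{a}tra\c{s}cu}

\title{Take Just Enough Time:\\ The Exact Threshold for Dynamic Connectivity with Wide Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the amortized cell-probe complexity of fully dynamic connectivity
in general graphs for all cell sizes $w$ from polylogarithmic upwards. For
$\lg^{10} n\le w\le n$, we give a \emph{deterministic} data structure that
makes $O(\lg n/\lg w)$ probes per operation. It runs in external memory, where
it uses $O(\log_B n)$ block transfers per operation for blocks of
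$B\ge\lg^9 n$ words. This matches lower bounds that date from the 1990s.

We also show that the bound is a sharp threshold. If the update time is
$o(\lg n/\lg w)$, then the query time is $n^{1-o(1)}$, even with amortization
and Las Vegas randomization. \PT{} and Thorup discovered such a jump for cells
of $O(\lg n)$ bits, by a proof that gives nothing once $w\ge\lg^2 n$.
\end{abstract}

\section{Introduction}

How much time must be spent on an edge update in order to keep any useful
record of the connectivity of a graph? \PT{} and Thorup~\cite{PT11} showed that
this question has a threshold answer. With cells of $O(\lg n)$ bits,
sublogarithmic updates leave the queries with almost linear work, while
slightly superlogarithmic updates make everything fast. For wider cells, and
for external memory, neither side of this picture was available. The proof of
the threshold breaks down, and we know of no earlier algorithm for general
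graphs that gets below $\lg n$ at any polylogarithmic cell size. We supply both
sides, and they meet up to a constant factor.

\subsection{Our Results}

In \emph{fully dynamic connectivity}, a graph on $n$ vertices starts with no
edges and undergoes the following operations:
\begin{description}
\item[$\proc{Insert}(u,v)$, $\proc{Delete}(u,v)$:] Add or remove the edge $uv$.
\item[$\proc{Connected}(u,v)$:] Report whether some path joins $u$ and $v$.
\end{description}
The amortized update and query times are $t_u\ge1$ and $t_q$ if, after an
initialization of cost $O(n)$, any $U$ updates and $Q$ queries cost at most
$Ut_u+Qt_q$. In the cell-probe model, the cost is the number of accesses to
cells of $w$ bits, and an address fits in a cell. In external memory, the cost
is the number of transfers (I/Os) of blocks of $B$ words, where a word has
$O(\lg n)$ bits.

\begin{theorem}\label{thm:upper}
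Let $\lg^9 n\le B\le n$. Fully dynamic connectivity can be solved
deterministically with $O(\log_B n)$ amortized I/Os per operation, using $O(B)$
words of internal memory. Hence, for $\lg^{10} n\le w\le n$, it can be solved
deterministically with $t_u=t_q=O(\lg n/\lg w)$ in the cell-probe model.
\end{theorem}

The second statement follows from the first by taking
$B=\lceil w/\lg n\rceil$ and saving the internal memory in $O(1)$ cells between
operations. Our second result says that the update time cannot be improved by
more than a constant factor, even if the queries are allowed to be very slow.

\begin{theorem}\label{thm:lower}
For every $\eps\in(0,1)$ there is a $\delta>0$ such that the following holds
for all large $n$ and all $w\ge\lg n$. If a cell-probe data structure for fully
dynamic connectivity has $t_u\le\delta\lg n/\lg w$, then $t_q\ge n^{1-\eps}$.
This holds for amortized expected times and Las Vegas randomization.
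\end{theorem}

For polylogarithmic $w\ge\lg^{10}n$, the complexity of the problem is therefore
$\Theta(\lg n/\lg\lg n)$, and Las Vegas randomization does not help.
Theorem~\ref{thm:lower} applies to external memory as well, provided that the
internal memory has size $B^{O(1)}$: take a cell large enough to hold all of
it. So the complexity in that model is $\Theta(\log_B n)$ for the block sizes
of Theorem~\ref{thm:upper}.

Theorem~\ref{thm:upper} also bears on the search for higher lower bounds. The
cell-sampling bounds of Larsen~\cite{Lar12} and Ko~\cite{Ko26a} have the form
$\Omega((\lg n/\lg(wt_u))^2)$, so they survive at every polylogarithmic cell
size. Ko~\cite{Ko26b} has recently obtained amortized bounds of this kind for
graph problems such as triangle detection and subgraph connectivity. No
argument with this tolerance for wide cells can prove an amortized
superlogarithmic bound for connectivity, even against deterministic data
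structures.

\paragraph{What is not covered.}
Our algorithm needs wide cells, and it does not improve the known bounds for
$w=\Theta(\lg n)$. At that cell size, the threshold of~\cite{PT11} is also
higher than ours by a factor of $\lg\lg n$. The algorithm is amortized, and we
prove nothing new about worst-case update times. We have not tried to minimize
the exponents $9$ and $10$.

\subsection{Earlier Bounds}

Henzinger and King~\cite{HK99} obtained the first polylogarithmic amortized
bound, using randomization. Holm, de Lichtenberg and Thorup~\cite{HLT01}
achieved $O(\lg^2 n)$ deterministically, and Wulff-Nilsen~\cite{Wul13} improved
this to $O(\lg^2 n/\lg\lg n)$. With randomization, Thorup~\cite{Tho00} reached
$O(\lg n\,(\lg\lg n)^3)$, and Huang, Huang, Kopelowitz, Pettie and
Thorup~\cite{HHKPT23} reached $O(\lg n\,(\lg\lg n)^2)$. Polylogarithmic
worst-case bounds are known with randomization~\cite{KKM13,MPY26}.

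On the other side, the chronogram method of Fredman and Saks~\cite{FS89} was
applied to connectivity by Miltersen et al.~\cite{MSVT94} and by Henzinger and
Fredman~\cite{HF98}, and gives $\max\{t_u,t_q\}=\Omega(\lg n/\lg w)$. \PT{} and
Demaine~\cite{PD06} proved $\Omega(\lg n)$ for $w=\Theta(\lg n)$. For external
memory they proved the trade-off $t_q(\lg B+\lg(t_u/t_q))=\Omega(\lg n)$.
These trade-offs are gradual. The jump to $n^{1-o(1)}$ is due to \PT{} and
Thorup~\cite{PT11}. Their simulation pays $w$ bits for each cell that carries
information between two time intervals. For general $w$, it therefore gives the
jump only below an update time of about $(\lg^2 n)/w$.

\paragraph{Many promotions for one probe.}
The deterministic algorithm of~\cite{HLT01} raises the level of each edge up to
$\lg n$ times. Even one probe per raise is too much for us, and the edges to be
raised are scattered throughout memory. We nevertheless run that algorithm
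unchanged, on a summary of the graph that fits in internal memory. The spanning
forest is covered by clusters, and each cluster exhibits the first few non-tree
edges of every kind that lie inside it. We examine edges in one fixed global
order. Consequently, if both ends of an edge lie in the tree being searched,
they come up together, and we need not look up either of them. We go to disk
only when a cluster runs out of exhibited edges, and by then it has seen enough
raises to pay for the trip.

The clusters are those of Frederickson's topology trees~\cite{Fre97}, which
Callahan, Goodrich and Ramaiyer~\cite{CGR95} adapted to external memory.
Keeping information on all levels in one tree of clusters follows the top-tree
algorithms of~\cite{HLT01,HRT18}, and holding the smallest items of a subtree
at its root is the idea behind priority search trees~\cite{McC85}. We need to
walk up from a vertex, and parent pointers are expensive to maintain in a tree
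of large degree (see~\cite{AABV99}). We get around this by rebuilding on a
geometric schedule, in the manner of Bentley and Saxe~\cite{BS80}.

The lower bound uses the grid of permutations from~\cite{PD06}, and the color
test and retrieval dictionary from~\cite{PT11}. To defeat wide cells, we make
the tests sparse. We then use cell sampling~\cite{PTW10,Lar12} repeatedly, to
find tests that cover much of the grid while sharing a very small set of cells.

\section{A Cluster Hierarchy in External Memory}\label{sec:hier}

Throughout the paper, $n$ is assumed to be large. Let $F$ be a dynamic forest
of maximum degree $3$ on $N$ vertices, where $n\le N\le n^{O(1)}$. Let
$\beta=2^r$ be the largest power of two that is at most $B^{1/30}$. Put
$g=\lfloor\beta^{1/20}\rfloor$ and $h=\lceil\log_g N\rceil=O(\log_B n)$.

The hierarchy consists of \emph{nodes}, which are sets of vertices. Each single
vertex is a node of \emph{tier} $h+1$. The other nodes are \emph{clusters}. A
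cluster has a tier in $\{1,\dots,h\}$ and is the disjoint union of at most
$\beta$ nodes of higher tier, its \emph{children}. A node has at most one
parent, and it is \emph{free} if it has none. The free nodes partition the
vertices, and every vertex lies in at most $h$ clusters.

An edge of $F$ with exactly one endpoint in a node is \emph{external} to it,
and that endpoint is a \emph{boundary vertex}. The \emph{degree} of a node is
its number of external edges. A node of positive degree will always be
connected in $F$, and will either have degree at most $2$ or consist of a
single vertex. In particular, it has at most two boundary vertices.

To \emph{open} a free cluster is to destroy it, which makes its children free.
The operation $\proc{Expose}(v)$ opens all clusters containing $v$, starting
with the free one. We call $v$ \emph{exposed} when it is a free node.

Each node has a \emph{state} of $s=O(\lg^4 n)$ words, which includes its
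external edges. The rest of the state is defined by the application, which must
provide two procedures that run in internal memory:
\begin{itemize}
\item one that computes the state of a new cluster from the current states of
  its children;
\item one that computes the current states of the children of a cluster $C$
  from the current state of $C$ and from the states that the children had when
  $C$ was created.
\end{itemize}
The application works in \emph{steps}. In one step it may call \proc{Expose}
four times, read and modify the states of the free nodes, and link or cut edges
of $F$ whose two endpoints are exposed. Between steps, the hierarchy is allowed
to open and create clusters.

\begin{lemma}\label{lem:hier}
After an initialization with $O(N)$ I/Os, steps can be executed with $O(h)$
amortized I/Os each. The current states of all free nodes are in internal
memory during every step.
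\end{lemma}

\begin{proof}
The \emph{record} of a cluster holds the states of its children as of its
creation. It takes $O(\beta s)=O(B)$ words, so a free cluster can be opened
with $O(1)$ I/Os. The records of one tier are stored in an array.

\medskip\noindent\emph{Grouping.}
Suppose that the vertices are partitioned into $x$ nodes. These nodes form a
forest of maximum degree $3$. Call an edge of this forest \emph{eligible} if
the degrees of its two nodes sum to at most $4$. In one \emph{round}, we merge
the pairs of a maximal matching of eligible edges, and we also merge the nodes
of degree $0$ in arbitrary pairs. Every merged set has degree at most $2$, and
it is connected if its degree is positive.

Suppose that $y$ nodes have positive degree and that $\lambda$ of them are
leaves. Then at least $y/8$ edges are eligible. If $\lambda\ge y/4$, this holds
because every edge at a leaf is eligible. Otherwise, note that there are at
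least $y-\lambda/2$ edges and at most $\lambda$ nodes of degree $3$, so at
least $y-3.5\lambda\ge y/8$ edges avoid those nodes. An eligible edge touches
at most two other edges, so the matching has size at least $y/24$. A round thus
leaves at most $\frac{23}{24}x+\frac12$ sets. After $r$ rounds there are at
most $x/\beta^{1/17}+12$ sets, each made of at most $\beta$ of the original
nodes. To \emph{group} the nodes is to make each of these sets a cluster.

\medskip\noindent\emph{Schedule.}
For $0\le j\le h$, let $A_j$ be the set of nodes of tier greater than $j$ that
have no parent of tier greater than $j$. So $A_0$ is the set of free nodes and
$A_h$ is the set of vertices. A step frees at most $f=4h\beta$ nodes. Define
\[
 p_j=\lceil\lg^3 n\rceil\, g^{j-1},\qquad N_j=2f\,p_{j+1}.
\]
After step $t$, let $\ell\le h$ be the largest tier, if any, such that $p_\ell$
divides $t$. We open all clusters of tiers $1,\dots,\ell$, in this order. Then,
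for $j=\ell,\dots,1$, we group $A_j$ into clusters of tier $j$, and we say that
tier $j$ is \emph{rebuilt}. The initialization builds all tiers in the same
way.

We claim that $|A_j|\le N_j$ at all times. This is clear for $j=h$. For $j<h$,
it follows by downward induction. Just after tier $j+1$ is rebuilt, we have
$|A_j|\le N_{j+1}/\beta^{1/17}+12\le N_j/2$. Rebuilding lower tiers does not
change $A_j$, and the next $p_{j+1}$ steps add at most $fp_{j+1}=N_j/2$ nodes
to it. In particular, the free nodes take $N_0s=O(\beta\lg^8 n)=O(B)$ words.

\medskip\noindent\emph{Walking up from a vertex.}
Every node $X\in A_j$, for $j\ge1$, has a \emph{$j$-name}. The $h$-name of a
vertex is its number, and the $j$-name of a cluster of tier $j+1$ is its index
in its array. When a step opens a cluster of tier $j'$, it gives each child a
new name $(t,i)$, where $t$ is the number of the step and $i\le f$ is a counter
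within the step. This becomes the child's $j$-name for all $j<j'$. We write the
new names into the record of the opened cluster and mark the record as opened.
A node also keeps its names in its state, which costs $O(h)$ words.

If a $j$-name in $A_j$ has the form $(t,i)$, then it was issued after the last
rebuild of tier $j+1$. The $j$-names can therefore be used to index an array
$T_j$ of length $O(N_j)$. Whenever tier $j$ is rebuilt, we write $T_j$ anew. For
each node of $A_j$, it gives the parent and the position of the node in the
parent's record.

To find the clusters above $v$, we go through $j=h,\dots,1$, holding the
$j$-name of the node $X\in A_j$ that contains $v$. If this name was issued
after the last rebuild of tier $j$, then $X$ has no parent of tier $j$, and its
$(j-1)$-name is the same. Otherwise, we look up the parent $P$ in $T_j$. If $P$
is marked as opened, then its record gives the $(j-1)$-name of $X$. If it is
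not, then $P$ contains $v$, and we continue with $P$ and its index. Thus
\proc{Expose} takes $O(h)$ I/Os.

\medskip\noindent\emph{Cost of rebuilding.}
We rebuild by sorting and scanning, as in~\cite{CGG95}. Opening all clusters of
one tier takes $O(1)$ sorts and scans. So does writing the new records, states
and table of a tier, once its sets are known. A round of grouping needs a
maximal independent set in the conflict graph of the eligible edges, which has
maximum degree $2$. This can be found deterministically with $O(\lg^* n)$
exchanges of messages between neighbors~\cite{CV86,GPS88}, and each exchange
takes $O(1)$ sorts. Since $hr=O(\lg n)$, rebuilding tiers $\ell,\dots,1$ takes
$O(\lg n\lg^* n)$ sorts of $O(N_\ell\beta s)$ words each. With binary merge
sort, the cost is $O(\lg^3 n\cdot(1+N_\ell\beta s/B))$ I/Os. Spread over
$p_\ell$ steps, this is
\[
 O\bigl(1+\lg^3 n\cdot fg\beta s/B\bigr)=O\bigl(1+\beta^3\lg^8 n/B\bigr)=O(1)
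\]
per step, because $B/\beta^3\ge B^{0.9}\ge\lg^8 n$. Summing over $\ell$ gives
$O(h)$. During the initialization, each tier has at most $N$ nodes, so its cost
is $O(\lg^3 n\cdot(1+N\beta s/B))=O(N)$.
\end{proof}

\section{Upper Bound for Dynamic Connectivity}

We now prove Theorem~\ref{thm:upper}. By Lemma~\ref{lem:hier}, it suffices to
implement each operation in $O(1)$ amortized steps.

We may assume that the maximum degree is $3$. Indeed, let each original vertex
be the start of a path. To insert $uv$, append a fresh vertex to the path of
$u$, append another to the path of $v$, and join these two vertices. To delete
$uv$, delete only the joining edge, which we find in a B-tree indexed by $uv$.
We work in phases. A phase that starts with $m$ edges lasts for $n+m$
operations, and begins by initializing $N=O(n+m)$ vertices and inserting the
$m$ edges. This adds $O(h)$ to the amortized cost.

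\paragraph{The level algorithm.}
We recall the algorithm of Holm, de Lichtenberg and Thorup~\cite{HLT01}. It
maintains a spanning forest $F$, and each edge has a \emph{level}. Let $F_i$
consist of the tree edges of level at least $i$. A new edge gets level $0$, and
it becomes a tree edge if it joins two trees of $F$. Deleting a non-tree edge
requires no further work. After deleting a tree edge $uv$ of level $\ell$, we
do the following for $i=\ell,\dots,0$:
\begin{enumerate}
\item Let $T$ be the smaller of the trees of $F_i$ that contain $u$ and $v$.
  Raise all tree edges of level $i$ in $T$ to level $i+1$.
\item Examine the non-tree edges of level $i$ that have an endpoint in $T$, in
  any order. If such an edge has both endpoints in $T$, raise it to level
  $i+1$. If not, make it a tree edge and stop.
\end{enumerate}
It is shown in~\cite{HLT01} that $F$ remains a spanning forest and that no
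level exceeds $L=\lfloor\lg N\rfloor$.

We identify an edge by the numbers of its endpoints, and we examine edges in
lexicographic order. A non-tree edge has two \emph{ends}, one at each endpoint,
and both ends have the level of the edge. We order the ends by their edges, so
the two ends of an edge are consecutive. For vertices $p,q$ in the same tree of
$F$, let $b(p,q)$ be the minimum level on the path between them, with
$b(p,p)=\infty$.

\paragraph{States.}
The state of a vertex lists its incident edges, with their levels and their
status as tree or non-tree edges. A vertex \emph{tracks} all of its ends, and
it forms a single \emph{group}. A cluster of degree $0$ has no groups and
tracks nothing.

Now let $C$ be a cluster of positive degree, with boundary vertices $x$ and
$y$, where possibly $x=y$. The \emph{signature} of $p\in C$ is the pair
$(b(p,x),b(p,y))$. The \emph{groups} of $C$ are the classes of vertices that
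have equal signatures when $C$ is created. Each boundary vertex is a group by
itself. The two smallest among $b(p,x)$, $b(p,y)$ and $b(x,y)$ are always
equal, so there are $O(L)$ groups.

Let $k=2hL+1$. When $C$ is created, we consider, for each group and each level,
the ends of that level in that group that are tracked by the children of $C$.
The cluster $C$ \emph{tracks} the first $k$ of them, or all of them if there
are fewer. The groups and the set of tracked ends stay fixed for the life of
$C$. The state of $C$ contains:
\begin{itemize}
\item the external edges, with their current levels;
\item the size and the current signature of each group;
\item the group and the current level of each tracked end;
\item for each group and each level, the first untracked end, if there is one.
\end{itemize}
This takes $O(L^2k)=O(\lg^4 n)$ words.

Our implementation will obey three rules. An edge is inserted, deleted or made
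a tree edge only while both of its endpoints are exposed. A tree $T$ is raised
only while it contains an exposed vertex. An end is raised only if it is
tracked by the free node that contains it. Under these rules, nothing ever
changes inside a cluster of degree $0$. The next lemma describes what can
happen in the other clusters.

\begin{lemma}\label{lem:local}
Let $C$ be a cluster of positive degree with boundary vertices $x,y$, and let
$b_0$ be the function $b$ at the creation of $C$. Throughout the life of $C$:
\begin{enumerate}
\item[(a)] The tree edges and the ends at the vertices of $C$ stay the same,
  and ends not tracked by $C$ keep their levels.
\item[(b)] Vertices in the same group have the same signature. If a tree $T$ of
  $F_i$ contains a vertex outside $C$, then $T\cap C$ is a union of groups.
\item[(c)] For all $p,q\in C$,
  \[ b(p,q)=\max\bigl\{\,b_0(p,q),\ \min\{b(p,x),b(q,x)\},\
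     \min\{b(p,y),b(q,y)\}\,\bigr\}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the rules, because an end that $C$ does not track is not
tracked by any ancestor of $C$ either.

For (b), a tree $T$ of $F_i$ with a vertex outside $C$ can enter $C$ only
through $x$ or $y$. So $p\in C$ lies in $T$ if and only if $b(p,z)\ge i$ for
some $z\in\{x,y\}\cap T$. Raising such a tree changes $b(p,z)$ from $i$ to
$i+1$ when $z\in T$, and has no other effect on signatures. Equal signatures
therefore remain equal.

In (c), the left side is at least the right side, since levels only increase
and $b(p,q)\ge\min\{b(p,z),b(q,z)\}$ for every $z\in C$. Suppose that
$b(p,q)>b_0(p,q)$, and consider the last raise that changed $b(p,q)$, say from
$i$ to $i+1$. The raised tree contained $p$, $q$ and an exposed vertex, so it
also contained some $z\in\{x,y\}$. Ever since that raise, both $b(p,z)$ and
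$b(q,z)$ have been at least $i+1=b(p,q)$.
\end{proof}

We can now provide the two procedures required in Section~\ref{sec:hier}. Given
the current states of a connected set of nodes, we can compute $b(p,z)$ for
every boundary vertex $z$ of one of these nodes and every vertex $p$ in their
union. The reason is that the path from $p$ to $z$ crosses each intermediate
node from one boundary vertex to another. The value depends only on the group
of $p$. Hence the groups of a new cluster are unions of groups of its children,
and we can compute their signatures and sizes. The first untracked end of a
given group and level is either a first untracked end recorded by a child, or
an end that a child tracks and the new cluster drops.

When we open $C$, the stored states of the children give us the values of $b_0$
that we need. They also tell us which group of $C$ contains each group of each
child. Lemma~\ref{lem:local}(c) then gives the current signatures in the
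children, and the current levels of the edges between children. The levels of
the external edges of $C$, and of the ends that $C$ tracks, are copied from the
state of $C$. By Lemma~\ref{lem:local}(a), nothing else has changed.

\paragraph{Operations.}
Every operation on $u$ and $v$ starts a step by exposing both vertices. We can
then see, in the forest of free nodes, whether $u$ and $v$ are connected. This
suffices for a query, an insertion, or the deletion of a non-tree edge.

After deleting a tree edge, we run the level algorithm on the states of the
free nodes. The trees of $F_i$ that contain $u$ and $v$ are unions of groups,
so we know their sizes and can choose $T$. We raise $T$ by updating the
signatures, as in the proof of Lemma~\ref{lem:local}(b), together with the
levels of the external edges.

Let $e$ be the first non-tree edge of level $i$ with an end in $T$. If $e$ has
untracked ends in $T$, then one of them is the first untracked end of level $i$
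in its group. So the states reveal $e$, and they also reveal which of the
following cases we are in:
\begin{itemize}
\item Both ends of $e$ are in $T$ and tracked. We raise them in internal memory
  and continue.
\item Exactly one end of $e$ is in $T$, and it is tracked. We expose the
  endpoints of $e$, make $e$ a tree edge, and stop.
\item Some end of $e$ in $T$ is untracked. We say that the step is
  \emph{blocked}. We expose the endpoints of $e$, handle $e$ as the level
  algorithm prescribes, and end the step. If the deletion is unfinished, the
  next step exposes $u$ and $v$ again and resumes the search in $T$.
\end{itemize}
Each step calls \proc{Expose} at most four times, and the three rules are
obeyed. The efficiency of the algorithm rests on the following bound.

\begin{lemma}\label{lem:blocked}
The number of blocked steps is at most the number of edge insertions.
\end{lemma}

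Every operation has at most one step that is not blocked. The lemma therefore
gives $O(1)$ amortized steps per operation, and Theorem~\ref{thm:upper}
follows.

\paragraph{Proof of Lemma~\ref{lem:blocked}.}
Suppose that a step is blocked at level $i$ by an untracked end $z$ of $e$ in
$T$. Among the clusters that contain $z$ and do not track it, let $C$ be the
one of highest tier. The child of $C$ that contains $z$ does track it, and $z$
already had level $i$ when $C$ was created. So $C$ dropped $z$ in favor of $k$
earlier ends in the same group, all of which had level $i$ at that time.

These $k$ ends still exist by Lemma~\ref{lem:local}(a), and they lie in $T$ by
Lemma~\ref{lem:local}(b). At most one of them belongs to $e$. The others belong
to edges that precede $e$, so by the choice of $e$ they no longer have level
$i$. Thus at least $k-1$ ends in $C$ have been raised during the life of $C$.
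We charge the blocked step to these raises. The step opens $C$, so $C$ is never
charged again.

A raised end lies in at most $h$ clusters, and each inserted edge accounts for
at most $2L$ raises of ends. The number of blocked steps per insertion is
therefore at most $2hL/(k-1)=1$. \qed

\section{Lower Bound for Dynamic Connectivity}

We turn to Theorem~\ref{thm:lower}. Suppose that $t_u\le\delta\lg n/\lg w$ and
$t_q<n^{1-\eps}$, where $\delta$ is sufficiently small in terms of $\eps$.
Since $t_u\ge1$, we have $\lg w\le\delta\lg n$. We also have
$t_u\le\delta\lg n\le w$. All hidden constants in this section are absolute.

Let $\Lambda=C$ be the largest power of two that is at most $n^{\eps/8}$, and
let $M$ be the largest power of two with $M(\Lambda+1)+C\le n$. Let $D$ be a
power of two in $[w^3,2w^3]$, and put $m=M/D$. Then $D\le\Lambda$ and
$DC\max\{1,t_q\}\le M$.

Our graph has columns $0,\dots,\Lambda$ of $M$ vertices each. A perfect
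matching $\pi_j$ joins column $j-1$ to column $j$. There are also $C$
\emph{color vertices}, each permanently adjacent to its own $M/C$ vertices of
column $0$. The \emph{color} of a vertex is the color vertex in its component.
We divide each column into $m$ \emph{strips} of $D$ vertices.

A \emph{test} is given by a column $j\ge1$, one vertex from each strip of that
column, and a claimed color for each of these vertices. The test first joins
each chosen vertex to its claimed color vertex. Next, for $c=2,\dots,C$, it
asks whether color vertices $c-1$ and $c$ are connected, and then joins them.
Finally, it deletes all the edges that it inserted. The test \emph{passes} if
all the answers are negative. This happens exactly when all the claims are
correct, because a false claim connects two colors $c'<c$ before the query
for $c$ is asked.

The hard sequence builds the graph with arbitrary matchings and then runs
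rounds $t=1,\dots,2\Lambda$. Round $t$ replaces $\pi_j$ by a uniformly random
matching, where $j-1$ is the bit reversal of $t\bmod\Lambda$. It then performs
$D$ tests. Each of these tests has a uniformly random column, a uniformly
random vertex in each strip, and correct claims. A round has $O(M)$ updates and
fewer than $DC$ queries, so the whole sequence makes $O(\Lambda Mt_u)$ probes
in expectation. We fix the coins of the data structure so that this bound still
holds. The data structure is then deterministic and never answers incorrectly.

Choose a \emph{target} test uniformly from those in the last $\Lambda$ rounds,
and let $t$ be its round. The target makes $O(mt_u)$ probes in expectation. Let
$H=\lfloor\log_D\Lambda\rfloor=\Omega(\eps\lg n/\lg w)$. For $1\le i\le H$,
\emph{epoch} $i$ consists of rounds $t-D^i+1,\dots,t-D^{i-1}$. Epoch $0$ is the
part of round $t$ that precedes the target. Let $W_i$ be the set of cells whose
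last write before the target was in epoch $i$, and put
$W_{<i}=\bigcup_{j<i}W_j$. Averaging over $t$ gives
\[
 \E|W_i|=O(D^iMt_u),\qquad \E|W_{<i}|=O(D^{i-1}Mt_u).
\]
Every epoch must contribute to the cost of the target:

\begin{lemma}\label{lem:epoch}
For each $i\in\{1,\dots,H\}$, the target reads at least $m/4000$ cells of $W_i$
in expectation.
\end{lemma}

The theorem is immediate from the lemma. The sets $W_i$ are disjoint, so
$mH=O(mt_u)$. Hence $t_u=\Omega(\eps\lg n/\lg w)$, which is a contradiction for
small $\delta$.

\paragraph{Proof of Lemma~\ref{lem:epoch}.}
Suppose that the lemma fails for $i$, and put $S=D^i$. Divide the columns
$1,\dots,\Lambda$ into $S$ \emph{blocks} of consecutive columns, all of the
same length. Pick a uniformly random offset, and \emph{select} the column at
that offset in every even-numbered block. Let $X$ be the set of vertices in the
selected columns, so $|X|=SM/2$. We will find a short encoding of the colors
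that $X$ has just before the target. These colors are hard to guess:

\begin{claim}\label{cl:entropy}
Condition on the position of the target, on the offset, and on all rounds
before epoch $i$. Then any given coloring of $X$ has probability at most
$2^{-0.95|X|\lg C}$.
\end{claim}

\begin{proof}
Any $S$ consecutive integers have distinct residues modulo $S$. By the bit
reversal, rounds $t-S+1,\dots,t$ therefore replace exactly one matching $\pi_j$
in each block. All but $S/D$ of these replacements occur in epoch $i$.
Condition also on the matchings drawn after epoch $i$, and reveal the colorings
of the selected columns from left to right. Suppose that the odd block
preceding a selected column had its replacement in epoch $i$. Then a fresh
uniform matching separates this column from all earlier selected columns, so
its coloring is uniform among those that use each color $M/C$ times. There are
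at least $C^M/(M+1)^C$ such colorings, and there are at least $S/2-S/D$ such
columns. For large $n$, we have
$(S/2-S/D)\,(M\lg C-C\lg(M+1))\ge0.95|X|\lg C$.
\end{proof}

A \emph{batch} $Q$ consists of one vertex from each strip of each selected
column, so it has $a=|X|/D=Sm/2$ vertices. With correct claims, a batch defines
$S/2$ tests. We run each of them separately, in place of the target, and let
$R(Q)$ be the set of all cells that they read. The column of the target is
uniform over all $S$ blocks. So, for a random offset and a uniformly random
batch,
\[
 \E|R(Q)|=O(Smt_u)=O(at_u),\qquad \E|R(Q)\cap W_i|\le Sm/4000=a/2000.
\]
Call $Q$ \emph{cheap} if $|R(Q)|=O(at_u)$ and $|R(Q)\cap W_i|\le a/10$. With a
suitable hidden constant, a random batch is cheap with probability at least
$0.99$. By Markov's inequality, the following event has probability at least
$1/2$ over the position of the target, the operations before it, and the
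offset:
\begin{equation}\label{eq:good}
 |W_i|=O(|X|t_u),\quad |W_{<i}|=O(|X|t_u/D),\quad
 \text{and at least half of all batches are cheap.}
\end{equation}
Assume that this event occurs. Writing down a cell costs $\Theta(w)$ bits, so
we cannot afford the cells read by $D$ arbitrary cheap batches. We need batches
that share their cells.

\begin{claim}\label{cl:cover}
There is a collection of at most $D$ cheap batches that together contain at
least $|X|/10$ vertices and read only $O(|X|/w)$ cells of $W_i$.
\end{claim}

\begin{proof}
Pad $W_i$ with dummy elements to a set $W$ with $|X|\le|W|=O(|X|t_u)$. We
choose batches in phases, and we stop as soon as they cover $|X|/10$ vertices.

At the start of a phase, a random batch contains at most $a/10$ covered
vertices in expectation. So at least $3/4$ of all batches contain at most
$0.4a$ covered vertices. Consequently, at least $1/4$ of all batches are cheap
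and contain at least $0.6a$ uncovered vertices. Let $Z\subseteq W$ be a random
subset of size $\lceil|W|/D\rceil\ge a$. It contains any given set of at most
$a/10$ elements with probability at least $(2D)^{-a/10}$. We can therefore fix
$Z$ and a family $\mathcal Q$ of these batches such that
$R(Q)\cap W_i\subseteq Z$ for all $Q\in\mathcal Q$, and such that $\mathcal Q$
contains at least a fraction $\frac14(2D)^{-a/10}$ of all batches.

During the phase, we repeatedly choose a batch of $\mathcal Q$ that still has
at least $0.3a$ uncovered vertices. Suppose that the phase ends because no such
batch is left. Let $Y$ be the set of vertices that were newly covered during
the phase, and write $|Y|=\rho|X|$. Every batch of $\mathcal Q$ has at least
$0.3a$ vertices in $Y$. For a random batch, the number of vertices in $Y$ is a
sum of independent indicators with mean $\rho a$. The Chernoff bound gives
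\[
 \left(\frac{e\rho}{0.3}\right)^{0.3a}\ \ge\ \frac14\,(2D)^{-a/10},
\]
so $\rho=\Omega(D^{-1/3})$. Hence there are $O(D^{1/3})$ phases, and their sets
$Z$ have total size $O(|W|/D^{2/3})=O(|X|t_u/w^2)=O(|X|/w)$. Each chosen batch
covers at least $0.3a$ new vertices, so we choose at most $D/3+1\le D$ batches.
\end{proof}

Let $R$ be the set of all cells read by the batches of Claim~\ref{cl:cover}.
Then $|R|=O(Dat_u)=O(|X|t_u)$. As in~\cite{PT11}, we separate $W_i\setminus R$
from $R\setminus W_i$ with a retrieval dictionary~\cite{DP08}. For any two
disjoint sets of addresses with $K$ elements in total, $O(K+\lg w)$ bits
suffice to describe a function that is $0$ on the first set and $1$ on the
second. (A random function works with probability $2^{-K}$, and there are at
most $2^{(w+1)K}$ pairs of sets. So some fixed list of $O(2^KKw)$ functions
serves all pairs.) Our encoding has four parts:
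\begin{itemize}
\item the chosen batches, in $O(Da\lg D)=O(|X|\lg w)$ bits;
\item the addresses and contents of the cells in $(R\cap W_i)\cup W_{<i}$, in
  $O(|X|)$ bits;
\item a function that is $0$ on $W_i\setminus R$ and $1$ on $R\setminus W_i$,
  in $O(|X|t_u)$ bits;
\item the colors of the uncovered vertices of $X$, in at most $0.9|X|\lg C$
  bits.
\end{itemize}
Both $\lg w$ and $t_u$ are at most $\delta\lg n$, while
$\lg C=\Omega(\eps\lg n)$. For small $\delta$, the total length is therefore at
most $0.92|X|\lg C$.

The decoder is given the information conditioned on in Claim~\ref{cl:entropy},
so it knows the memory at the start of epoch $i$. For each test of each chosen
batch, it simulates the test with all possible claims. When a simulation reads
a cell, the decoder applies the first of the following rules that fits:
\begin{itemize}
\item If this simulation has already written the cell, use the value written.
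\item If the cell is listed in the encoding, use the listed contents.
\item If the function is $1$ on the cell, use its contents from the start of
  epoch $i$.
\item Otherwise, abandon the simulation.
\end{itemize}
A cell handled by the third rule is in neither $W_i$ nor $W_{<i}$, so its old
contents are still correct. Every completed simulation is thus a true execution
of the data structure, and it passes only if its claims are correct. The
simulation with the correct claims reads only cells of $R$, so it is never
abandoned. The decoder therefore recovers the colors of all covered vertices,
and hence the coloring of $X$.

We have shown that whenever~\eqref{eq:good} holds, the coloring of $X$ is one
of fewer than $2^{0.92|X|\lg C+1}$ colorings that the decoder can output. By
Claim~\ref{cl:entropy}, this has probability $o(1)$. But~\eqref{eq:good} has
probability at least $1/2$. This contradiction proves Lemma~\ref{lem:epoch},
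and with it Theorem~\ref{thm:lower}. \qed

\end{document}
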